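\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\CCC}{\mathbf{C}}
\newcommand{\CS}{\mathcal{C}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\SBim}{\mathrm{SBim}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\str}{\operatorname{str}}
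\newcommand{\inv}{^{-1}}

\title[Formality of derived traces]{Formality and non-formality of derived traces of Soergel categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the cyclic bar complex of the category of Soergel bimodules as a dg
algebra, for every Coxeter group. It is a Hecke algebra over the ring of
differential forms, in which the Gysin maps of the reflection hyperplanes replace
the parameter. We use this to classify the Coxeter groups for which it is formal.
The formality conjecture of Gorsky, Hogancamp and Wedrich, proved for finite Weyl
groups by Ho and Li, holds for all finite and all right-angled Coxeter groups. It
fails for every irreducible affine Weyl group other than $\widetilde A_1$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Traces of Soergel bimodules}
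The derived vertical trace of a monoidal dg category is its cyclic bar complex.
This is a dg algebra, and it is the endomorphism algebra of the trace of the unit
object in the derived horizontal trace. To compute with the horizontal trace one
needs the dg algebra itself, and not only its homology.

Let $(W,S)$ be a Coxeter system of finite rank with Coxeter matrix $(m_{st})$. As
in \cite{GHW}, fix a reflection faithful balanced realization $V$ over $\C$. Put
$R=\Sym(V^*)$, let $\SBim(W)$ be the category of Soergel bimodules, and write
\[
A:=\CCC(\SBim(W)),\qquad \Omega:=\Sym(V^*\oplus V^*[1]),\qquad
H:=\Omega\rtimes\C[W].
\]
Here $\CCC$ is the cyclic bar complex and $\Omega=\HH_\bullet(R)$ is the algebra
of differential forms on $V$. Gorsky, Hogancamp and Wedrich proved that the
homology algebra of $A$ is $H$ \cite[Theorem 1.3]{GHW}, and conjectured that $A$
is formal \cite[Conjecture 1.7]{GHW}.

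Our first result lifts their theorem to the chain level. Consider the
$\Omega$-bimodules $\Omega_w:=\Omega w\subset H$. If $B$ is a dg algebra under
$\Omega$, the morphisms $\Omega_w\to B$ in the derived category of bigraded
bimodules form a $W$-graded ring
\[
E(B):=\bigoplus_{w\in W}\Hom(\Omega_w,B).
\]
For $s\in S$, the Koszul complex of the hyperplane $V^s$ defines a \emph{Gysin
map} $\nu_s\colon\Omega_s\to\Omega$, and so an element of every $E(B)$; see
Definition~\ref{def:gysin}.

\begin{theorem}\label{thm:hecke}
There are morphisms $T_s\colon\Omega_s\to A$ for $s\in S$, invertible in $E(A)$,
such that:
\begin{enumerate}
\item the $T_s$ satisfy the braid relations;
\item $T_s-T_s\inv=\nu_s$;
\item the products $T_w$ along reduced words give an isomorphism
$\bigoplus_w\Omega_w\to A$.
\end{enumerate}
These properties determine $A$ up to quasi-isomorphism of bigraded dg algebras
under $\Omega$.
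\end{theorem}

The map $\nu_s$ is zero on homology, which accounts for the group algebra in $H$.
However, it is not zero in the derived category.

\subsection{Formality}
Call distinct $s,t\in S$ \emph{adjacent} if $m_{st}<\infty$, and let $\Gamma$ be
the resulting graph on $S$. In particular, commuting generators are adjacent. A
subset $J\subset S$ is \emph{spherical} if $W_J$ is finite, and \emph{irreducible}
if its Coxeter diagram is nonempty and connected.

\begin{definition}
The system $(W,S)$ is \emph{admissible} if the following hold.
\begin{itemize}
\item[(A1)] Every clique of $\Gamma$ is spherical.
\item[(A2)] Let $J$ be irreducible and spherical, and let $D\subset S\setminus J$
be connected in $\Gamma$. If every element of $J$ is adjacent to an element of
$D$, then some element of $D$ is adjacent to all elements of $J$.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:main}
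If $(W,S)$ is admissible, then $\CCC(\SBim(W))$ is quasi-isomorphic to
$\HH_\bullet(R)\rtimes\C[W]$ as a bigraded dg algebra. If $(W,S)$ is not
admissible, then $\CCC(\SBim(W))$ is not formal, even after forgetting the
internal grading.
\end{theorem}

Condition (A2) is automatic if $\Gamma$ is complete or if $|J|=1$. Hence:

\begin{corollary}
The dg algebra $\CCC(\SBim(W))$ is formal for all finite and all right-angled
Coxeter groups. If all $m_{st}$ are finite, it is formal if and only if $W$ is
finite. In particular, it is not formal in any irreducible affine type other than
$\widetilde A_1$.
\end{corollary}

\begin{example}\label{ex:pyramid}
Condition (A2) fails if $\Gamma$ has an induced cycle of length at least four
containing an edge with $m_{st}\geq3$. It can also fail without such a cycle. Take
$S=\{a,b,c,x,y\}$ with $m_{ab}=m_{bc}=3$, $m_{ay}=m_{cx}=\infty$ and all other
labels $2$, and consider $J=\{a,b,c\}$, $D=\{x,y\}$.
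\end{example}

\subsection{Comparison with character sheaves}
The closest earlier result is due to Ho and Li \cite{HL}, who proved formality
when $W$ is the Weyl group of a reductive group. They identify the horizontal trace
with graded unipotent character sheaves, and then use Li's transcendental
description of the derived category of character sheaves \cite{Li1}; see also
\cite{Li2}. As far as we know, the conjecture was open for the non-crystallographic
finite groups and for infinite groups. Our proof uses no sheaves. It shares with
\cite{Li2} the idea of using a second grading to reduce higher coherences to
identities in an ordinary category. Unlike \cite{HL}, we treat only the vertical
trace.

\subsection{Comparison with deformations of group algebras}
Etingof and Rains \cite{ER} observed that the Hecke algebra can be generated by
involutions, at the price of deforming the dihedral relations. We make the same
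change of generators in Theorem~\ref{thm:hecke}. The dihedral relations then fail
to second order in $\nu$ whenever $3\leq m_{st}<\infty$. For finite $W$ the error
can be averaged away. In general it is measured by winding numbers of large loops
in the Cayley graph.

\subsection{Organization of the paper}
Section~\ref{sec:facts} contains the homological algebra we need, and
Section~\ref{sec:hecke} proves Theorem~\ref{thm:hecke}. Section~\ref{sec:formal}
establishes formality for admissible systems. In Section~\ref{sec:obstruction} we
compute an obstruction to formality, and in Section~\ref{sec:loops} we show that it
is nonzero for all other systems.

\section{Facts from homological algebra}\label{sec:facts}

\subsection{Cyclic bar complexes}\label{ss:bar}
Complexes have a cohomological degree and a \emph{weight}, which is half of the
internal degree. Maps preserve the weight unless stated otherwise, although hom
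complexes in dg categories contain morphisms of all weights. The algebra $\Omega$
is generated by $x\in V^*$ and $\theta_x=dx$, of weight $1$ and of degrees $0$ and
$-1$. We put $R^e=R\otimes R$ and write Hochschild chains as $a_0[a_1|\cdots|a_n]$.

We use the following standard facts; see \cite[Sections 5 and 6.1]{GHW}. The
shuffle product is a natural, associative and graded commutative chain map
$\CCC(\mathcal A)\otimes\CCC(\mathcal B)\to\CCC(\mathcal A\otimes\mathcal B)$. The
assignment $x\mapsto x[\,]$, $\theta_x\mapsto1[x]$ is a $W$-equivariant
quasi-isomorphism of dg algebras $\Omega\to\CCC(R)$. Thus $\CCC$ takes
$R^e$-linear dg categories and functors to dg $\Omega$-bimodules and their maps. Up
to quasi-isomorphism, $\CCC$ is invariant under quasi-equivalences and under
adjoining shifts and cones, and it is additive in semi-orthogonal decompositions.
If $Z$ is the cone of a closed degree zero morphism $X\to Y$, then
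\begin{equation}\label{eq:cone}
\Id_Z[\,]-\Id_Y[\,]+\Id_X[\,]\quad\text{is a boundary.}
\end{equation}

\subsection{Twisted bimodules}
Let $\mathcal D$ be the monoidal derived $\infty$-category of bigraded
$\Omega$-bimodules. Its algebra objects are the dg algebras under $\Omega$,
localized at quasi-isomorphisms \cite[3.4.1.7, 4.1.8.4, 4.4.1.28]{HA}. The product
of $g\colon\Omega_v\to B$ and $g'\colon\Omega_w\to B$ in $E(B)$ is the composite
\[
\Omega_{vw}=\Omega_v\otimes_\Omega\Omega_w\xrightarrow{g\otimes g'}
B\otimes^{\mathbb L}_\Omega B\longrightarrow B.
\]

Let $C=\Sym(V^*[1]\oplus V^*[2])=\bigoplus_nC_n$ be the Koszul dual coalgebra of
$\Omega$, where $C_n$ has weight $n$. Let $\Pi=\Omega\otimes C\otimes\Omega$ be the
Koszul resolution of the diagonal bimodule. It is $W$-equivariant, and the
coproduct of $C$ gives an equivariant diagonal $\Pi\to\Pi\otimes_\Omega\Pi$.

\begin{lemma}\label{lem:discrete}
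The full monoidal subcategory $\MM\subset\mathcal D$ of direct sums of bimodules
$\Omega_w$ is equivalent to an ordinary category. Consequently, let $B,B'$ be dg
algebras under $\Omega$ which lie in $\MM$ as bimodules. Any isomorphism $B\to B'$
in the homotopy category of $\mathcal D$ which respects units and multiplications
lifts to an equivalence of algebras.
\end{lemma}

\begin{proof}
For $M\in\MM$, the resolution $\Pi w$ of $\Omega_w$ identifies
$\mathrm{RHom}(\Omega_w,M)$ with the space of weight-preserving maps $C\to M$, with
some differential. The space $C_n$ lies in degrees $\leq-n$, while the weight $n$
part of $M$ lies in degrees $\geq-n$. So this complex vanishes in negative degrees,
and the mapping spaces of $\MM$ are discrete. Algebras in $\MM$ and their morphisms
are therefore the same as in its homotopy category.
\end{proof}

\subsection{Twisting cochains}\label{ss:twisting}
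Let $F$ be the cobar construction of $C$. It is a cofibrant dg algebra with a
$W$-equivariant quasi-isomorphism $F\to\Omega$, which is an isomorphism in weights
$\leq1$. In particular, $E(B)$ is defined for any dg algebra map $f\colon F\to B$.
Let $\KK(B)=\prod_n\KK_n(B)$ be the convolution algebra of weight-preserving maps
$C\to B$, where $\KK_n(B)$ consists of the maps from $C_n$. We call $n$ the
\emph{arity}. The map $f$ corresponds to a twisting cochain $\tau\in\KK^1(B)$, and
we have a ring isomorphism
\begin{equation}\label{eq:E}
E(B)\cong H^0\big(\KK(B)\rtimes\widehat W,\ d_B+[\tau,-]\big).
\end{equation}
Here $\widehat W=\{\hat w\}$ is a copy of $W$ acting through $C$ only. Indeed,
$\KK(B)\hat w$ is the complex of bimodule maps from the resolution
$(F\otimes C\otimes F)w$ to $B$, and the diagonal of this resolution induces the
convolution product.

Write $\KK=\KK(H)$. As above, it vanishes in negative degrees, and
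\[
\KK^0_n=\Hom(\Lambda^nV^*,\Lambda^nV^*)\otimes\C[W].
\]
We write elements of $\KK^0_n$ as sums of monomials
$\theta_{x_1}\xi_{v_1}\cdots\theta_{x_n}\xi_{v_n}w$. The odd variables $\xi_v$, for
$v\in V$, are dual to $V^*[1]\subset C$ and commute with $H$ in the graded sense.
The coefficient of $w$, multiplied by $w$, is the \emph{$w$-component}. We let $W$
act on $\KK$ by conjugation with the elements $w\hat w$, and denote this action by
a dot. It takes the $v$-component to the $wvw\inv$-component. It fixes the twisting
cochain $\tau_1\in\KK^1_1$ of the standard map $F\to\Omega\subset H$.

\begin{lemma}\label{lem:square}
Let $\tau_2\in\KK^1_2$ satisfy $[\tau_1,\tau_2]=0$, and let $u\colon W\to\KK^0_1$
be a group $1$-cocycle with $w\cdot\tau_2-\tau_2=[\tau_1,u(w)]$. Then $u\cup u$ is
zero in $H^2(W,\KK^0_2)$.
\end{lemma}

\begin{proof}
We use the resolution of a smash product, as in \cite{Negron}. Let $Q$ be the bar
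resolution of the trivial $\C[W]$-module. Then $(Q\otimes\Pi)\rtimes W$ is a
semi-free resolution of the $H$-bimodule $H$. The Alexander--Whitney map and the
diagonal of $\Pi$ give it a diagonal. Hence the total complex of group cochains of
$W$ with values in the dg algebra $(\KK,[\tau_1,-])$ computes the weight zero
Hochschild cohomology ring of the dg algebra $H$. This ring is graded commutative.

By hypothesis $\tau_2\pm u$, with the appropriate sign, is a cocycle of total
degree one. Its square is therefore a coboundary. Since $\KK$ vanishes in negative
degrees, the projection $\KK\to\KK^0$ is an equivariant map of dg algebras. Apply
it and take the arity two part.
\end{proof}

\subsection{Formality and weights}
The next argument is well known; compare \cite{Kaledin}.

\begin{lemma}\label{lem:weights}
A bigraded dg algebra over $\C$ which is formal after forgetting weights is formal
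as a bigraded dg algebra.
\end{lemma}

\begin{proof}
Take a minimal $A_\infty$-model with weight-preserving operations $\mu_i$, all
structures being strictly unital. Suppose $\mu_i=0$ for $2<i<n$. There is an
$A_\infty$-isomorphism $\phi$ to the structure with only $\mu_2$, which has
$\phi_1=\Id$ but need not preserve weights. If its first nonzero higher component
$\phi_j$ has $j<n-1$, then $\phi_j$ is a Hochschild cocycle. The exponential of the
corresponding coderivation is an automorphism of the target, and composing with its
inverse removes $\phi_j$. So we may assume $\phi_j=0$ for $1<j<n-1$. Then $\mu_n$
is, up to sign, the coboundary of $\phi_{n-1}$, and hence also of the
weight-preserving component of $\phi_{n-1}$. Use that component to gauge $\mu_n$
away. The composite of these gauge transformations, over all $n$, stabilizes in
each arity.
\end{proof}

\section{The Hecke presentation}\label{sec:hecke}

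\subsection{Rouquier complexes}
Let $\CS$ be a strictly monoidal model of the dg category of bounded complexes of
Soergel bimodules, with tensor product $\star$. It is $R^e$-linear. From now on we
replace $A$ by the quasi-isomorphic dg algebra $\CCC(\CS)$. Recall the complexes
\[
\Delta_s=\big(\underline{B_s}\xrightarrow{\mu}R(1)\big),\qquad
\Delta_s\inv=\big(R(-1)\xrightarrow{\delta}\underline{B_s}\big),
\]
where $B_s=R\otimes_{R^s}R(1)$ is in degree zero, $\mu$ is multiplication, and
$\delta(1)=\frac12(\alpha_s\otimes1+1\otimes\alpha_s)$. Up to homotopy equivalence
they are mutually inverse and satisfy the braid relations. The products $\Delta_w$
along reduced words generate a semi-orthogonal decomposition of $\CS$, indexed by
the Bruhat order \cite[Sections 7.1 and 7.2]{GHW}.

For $x\in V^*$, the element $x\otimes1-1\otimes s(x)$ of $R^e$ acts on $B_s$ by
$x(\alpha_s^\vee)\delta\mu$ and on $R$ by $x(\alpha_s^\vee)\mu\delta$. So it is
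null-homotopic on $\Delta_s^{\pm1}$; these are the homotopies used in \cite{GH}. Let
$R_w$ be the quotient algebra $R^e\to R$, $f\otimes g\mapsto f\,w(g)$.

Suppose $X$ is homotopy equivalent to the Rouquier complex of a braid lifting $w$.
Since $X$ is invertible, the above homotopies show that the cohomology of $\End(X)$
is $R_w$, in degree zero. Let $E_X\subset\End(X)$ be the subalgebra spanned by
morphisms of negative degree and closed morphisms of degree zero. The projection
$E_X\to R_w$ is an $R^e$-linear quasi-isomorphism. We define $T_X\in E(A)$ by
\[
T_X\colon\ \Omega_w\xrightarrow{\ \simeq\ }\CCC(R_w)\xleftarrow{\ \simeq\ }
\CCC(E_X)\longrightarrow A.
\]

\begin{lemma}\label{lem:braid}
We have $T_R=1$ and $T_{X\star Y}=T_XT_Y$. If $X\simeq Y$, then $T_X=T_Y$.
\end{lemma}

\begin{proof}
The first identity is clear. If $X,Y$ lie over $v,w$, then
$\star\colon E_X\otimes E_Y\to E_{X\star Y}$ is an $R$-balanced algebra map. It
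covers the map $R_v\otimes R_w\to R_{vw}$, $f\otimes g\mapsto f\,v(g)$. Composing
with the shuffle product gives a bimodule map
$\CCC(E_X)\otimes_\Omega\CCC(E_Y)\to\CCC(E_{X\star Y})$. It is strictly compatible
with the product in $A$, and it covers the map
$\CCC(R_v)\otimes_\Omega\CCC(R_w)\to\CCC(R_{vw})$ which extends
$\Omega_v\otimes_\Omega\Omega_w=\Omega_{vw}$. This proves multiplicativity.

If $X\simeq Y$, truncate the full subcategory on $X,Y$ in the same way, obtaining
$\mathcal E\subset\CS$. A homotopy equivalence identifies the cohomology of all four
hom complexes with $R_w$. This gives an $R^e$-linear quasi-equivalence
$\mathcal E\to R_w$ extending both projections. So both $T_X$ and $T_Y$ are
represented by $\CCC(R_w)\leftarrow\CCC(\mathcal E)\to A$.
\end{proof}

Put $T_s:=T_{\Delta_s}$.

\subsection{The quadratic relation}
Let $K_s=R^e\otimes\Sym(V^*[1])$ be the Koszul dg algebra resolving $R_s$. It has
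odd generators $\eta_x$ with $d\eta_x=x\otimes1-1\otimes s(x)$. Let $\PP\subset\CS$
be the full subcategory of complexes of sums of shifts of $R$. Then
$\Omega\to\CCC(\PP)$ is a quasi-isomorphism. Consider
\[
N_s=\big(\underline{R(-1)}\xrightarrow{\alpha_s}R(1)\big)\in\PP,
\]
and let $h\in\End^{-1}(N_s)$ be the identity map from the second term to the first.
Then $\eta_x\mapsto x(\alpha_s^\vee)h$ defines a map of dg $R^e$-algebras
$K_s\to\End(N_s)$.

\begin{definition}\label{def:gysin}
The \emph{Gysin map} is
$\nu_s\colon\Omega_s\simeq\CCC(K_s)\to\CCC(\PP)\simeq\Omega$.
\end{definition}

By \eqref{eq:cone}, $\nu_s$ sends the generator of $\Omega_s$ to the Euler
characteristic of $N_s$. So it is zero on homology.

\begin{lemma}\label{lem:quadratic}
We have $T_s-T_s\inv=\nu_s$.
\end{lemma}

\begin{proof}
Let $K_s$ act on $\Delta_s$ by $\eta_x\mapsto x(\alpha_s^\vee)\delta$. The chain
map $(\delta,\Id)\colon N_s\to\Delta_s$ commutes with the actions, so $K_s$ acts on
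its cone $Z$. Gaussian elimination gives $Z\simeq\Delta_s\inv$. The maps
$K_s\to E_{\Delta_s}$ and $K_s\to E_Z$ commute with the projections to $R_s$.
Hence the three maps $\CCC(K_s)\to A$ defined by $N_s$, $\Delta_s$ and $Z$
represent $\nu_s$, $T_s$ and $T_s\inv$.

Let $\mathcal J\subset\CS$ be the dg category with these three objects and with the
morphisms which commute with $K_s$ in the graded sense. Composition is an
$R^e$-linear dg functor $K_s\otimes\mathcal J\to\CS$. It induces a bimodule map
$\CCC(K_s)\otimes\CCC(\mathcal J)\to A$, where $\Omega$ acts on the first factor.
Our three maps are obtained by inserting the three identity morphisms in the second
factor. As $Z$ is also a cone in $\mathcal J$, \eqref{eq:cone} provides the
required homotopy of bimodule maps.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hecke}]
Invertibility, (1) and (2) follow from Lemmas~\ref{lem:braid} and
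\ref{lem:quadratic}. Moreover $T_w=T_{\Delta_w}$, so (3) is the additivity of $\CCC$
in semi-orthogonal decompositions. For infinite $W$, apply additivity to finite
Bruhat ideals and take the filtered union.

Let $B$ be another algebra with morphisms $T'_s$ satisfying (1)--(3), and let
$\Phi\colon A\to B$ be the bimodule isomorphism with $\Phi T_w=T'_w$. It is unital.
In both algebras,
\[
T_sT_w=\begin{cases}T_{sw}&\text{if }sw>w,\\
T_{sw}+T_w\circ(\nu_s\otimes\Id)&\text{if }sw<w.\end{cases}
\]
If $T_vT_w=\sum_yT_y\circ z_y$ with $z_y\colon\Omega_{vw}\to\Omega_y$, then
$T_sT_vT_w=\sum_y(T_sT_y)\circ(\Id\otimes z_y)$. By induction on $\ell(v)$ we get
$\Phi\circ(T_vT_w)=T'_vT'_w$. So $\Phi$ respects the multiplications, and
Lemma~\ref{lem:discrete} applies.
\end{proof}

On homology we recover \cite[Theorem 1.3]{GHW}. We identify the homology of $A$
with $H$ so that $w$ corresponds to the class of $\Id_{\Delta_w}$.

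\subsection{The leading term of the Gysin map}

\begin{lemma}\label{lem:leading}
Under \eqref{eq:E} we have
$\nu_s=(\pm\theta_{\alpha_s}\xi_{\alpha_s^\vee}+\text{terms of arity}\geq2)\,\hat s$,
with a sign independent of $s$.
\end{lemma}

\begin{proof}
The arity zero term vanishes because $\nu_s$ is zero on homology. The arity one
term is a linear map $V^*\to V^*$. The resolution $\Pi s$ contains $K_s$ as an
$R^e$-subcomplex. So, up to a universal sign, this linear map is the class of
\[
K_s\longrightarrow\Omega_s\xrightarrow{\nu_s}\Omega\longrightarrow\Omega^1_R[1]
\]
in the weight zero part of $\operatorname{Ext}^1_{R^e}(R_s,\Omega^1_R)$. There are
no coboundaries here, since the module $\Omega^1_R$ of one-forms vanishes in weight
zero.

We compute this class using the first term of the usual supertrace formula, for
which see \cite{Segal}. Choose homogeneous bases in all objects of $\PP$. Write
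$\partial$ for their differentials and $a'$ for the entrywise de Rham differential
of a matrix $a$. Define an $R$-linear map $\psi\colon\CCC(\PP)\to\Omega^1_R[1]$,
zero on longer chains, by
\[
\psi(a_0[\,])=\str(a_0\partial'),\qquad
\psi(a_0[a_1])=(-1)^{|a_0|}\str(a_0a_1').
\]
We check that $\psi d=0$. On $a_0[\,]$ this follows from
$[\partial,\partial']=(\partial^2)'=0$. Next,
\[
d(a_0[a_1])=(da_0)[a_1]-(-1)^{|a_0|}a_0[da_1]
+(-1)^{|a_0|}\big(a_0a_1-(-1)^{|a_0||a_1|}a_1a_0\big)[\,].
\]
Under $\psi$, the first two terms contribute $-\str(a_0[\partial',a_1])$ and the
last contributes its negative. On $a_0[a_1|a_2]$ the three terms cancel, by the
Leibniz rule and the cyclicity of the supertrace.

The restriction of $\psi$ to $\Omega$ is the projection to one-forms. The map
$K_s\to\Omega_s\simeq\CCC(K_s)$ is represented by $a\mapsto a[\,]$. So the class in
question is
$\eta_x\mapsto x(\alpha_s^\vee)\str(h\partial')=x(\alpha_s^\vee)\theta_{\alpha_s}$.
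\end{proof}

\section{Formality for admissible Coxeter systems}\label{sec:formal}

\subsection{An extension of the Coxeter group}
Evaluation on the generators of the $\Omega_w$ in homology gives a ring map
$\varepsilon\colon E(A)\to\C[W]$, with $\varepsilon(T_w)=w$. Let $\mathfrak n$ be
its kernel on $\Hom(\Omega,A)$. The elements of $\mathfrak n$ have representatives
of arity $\geq1$ in \eqref{eq:E}. As $A\cong H$ as bimodules, and $\KK^0_n=0$ for
$n>\dim V$, cocycles of degree zero and arity $>\dim V$ are coboundaries. Hence
$\mathfrak n$ is nilpotent. The set
\[
G:=\coprod_{w\in W}\{g\in\Hom(\Omega_w,A):\varepsilon(g)=w\}
=\coprod_{w\in W}(1+\mathfrak n)T_w
\]
is therefore a group, an extension of $W$ by $1+\mathfrak n$. For $J\subset S$, let
$G_J$ be its intersection with the subalgebra generated by the $T_s^{\pm1}$,
$s\in J$. If $m_{st}=2$ for all $s\in J$ and $t\in J'$, then $G_J$ and $G_{J'}$
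commute.

\begin{lemma}\label{lem:split}\leavevmode
\begin{enumerate}
\item If $G\to W$ splits, then $A\simeq H$ as bigraded dg algebras.
\item If $J$ is spherical, then $G_J\to W_J$ splits.
\item Let $\phi,\phi'$ be homomorphisms from a finite group $L$ to $G$ which agree
after projection to $W$. Then $\phi=\Ad(u)\phi'$ for some $u\in1+\mathfrak n$ which
commutes with every element centralizing both images.
\end{enumerate}
\end{lemma}

\begin{proof}
A splitting $\phi$ gives a unital multiplicative morphism
$\bigoplus_w\phi(w)\colon H\to A$ of bimodules, which is the identity on homology.
So (1) follows from Lemma~\ref{lem:discrete}. The kernel of $G_J\to W_J$ has the form
$1+\mathfrak n_J$, with $\mathfrak n_J$ a nilpotent algebra. It is filtered by the
normal subgroups $1+\mathfrak n_J^i$. The successive quotients are rational vector
spaces, on which $H^2(W_J,-)$ vanishes. This proves (2). For (3) take
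$u=|L|\inv\sum_{g\in L}\phi(g)\phi'(g)\inv$.
\end{proof}

Parts (1) and (2) already prove formality for all finite Coxeter groups.

\subsection{Gluing the splittings}
For $J\subset S$ let $J^\perp=\{x\in S: m_{xj}=2\text{ for all }j\in J\}$. We will
cut a Coxeter system along $J\cup J^\perp$ and reglue it by conjugations, much as
in the diagram twists of \cite{BMMN}. The induction requires a statement slightly
more general than the splitting of $G\to W$.

\begin{proposition}\label{prop:lift}
Let $(W',S')$ be admissible, and let $p\colon S'\to S$ satisfy
$m_{p(x)p(y)}=m_{xy}$ whenever $m_{xy}<\infty$. Then the induced homomorphism
$W'\to W$ lifts to $G$.
\end{proposition}

\begin{proof}
Call an irreducible spherical set $J\subset S'$ \emph{isolated} if all its
neighbours outside $J$ lie in $J^\perp$. Such a set is a component of the graph of
edges with $3\leq m_{xy}<\infty$. Call an irreducible spherical set \emph{bad} if it
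is not contained in an isolated one. We use induction on the maximal size of a bad
set, and then on the number of bad sets of that size.

If there are no bad sets, the isolated sets partition $S'$. Any two of them either
commute or have no adjacent elements. Lift each $W'_J$, for $J$ isolated, to
$G_{p(J)}$ by Lemma~\ref{lem:split}(2). All relations of $W'$ then hold.

Otherwise let $J$ be a bad set of maximal size. It is a maximal irreducible
spherical set. Let $D$ range over the connected components of
$S'\setminus(J\cup J^\perp)$, and let $J_D\subset J$ consist of the elements with a
neighbour in $D$. We have $J_D\neq J$. Indeed, otherwise (A2) gives $x\in D$ adjacent
to all of $J$, and then $J\cup\{x\}$ is irreducible, and spherical by (A1).

Let $S''$ be the disjoint union of $S'$ and a new copy $\widetilde J_D$ of each
$J_D$, and let $q\colon S''\to S'$ be the projection. The set $S''$ is covered by the
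\emph{pieces}
\[
J\cup J^\perp\qquad\text{and}\qquad S_D:=D\cup\widetilde J_D\cup J^\perp,
\]
any two of which meet in $J^\perp$. Put $m_{xy}=m_{q(x)q(y)}$ if $x,y$ lie in a
common piece, and $m_{xy}=\infty$ otherwise. Thus $q$ identifies each piece with a
subsystem of $S'$.

\emph{The system $S''$ is admissible.} Every clique lies in a piece, which gives
(A1). For (A2), let $I\subset S''$ be irreducible and spherical. Let $Y$ be a
connected set, disjoint from $I$, which contains a neighbour of each element of $I$.
There are four cases.
\begin{itemize}
\item If $I\subset J$, any neighbour of $I$ in $Y$ is adjacent to all of $I$.
\item If $I\subset\widetilde J_D$, then either $Y$ meets $J^\perp$ and we are done,
or $Y\subset S_D$ and we use (A2) for $S'$.
\item If $I\subset J^\perp$, apply (A2) to $I$ and $q(Y)$. An element $y$ is adjacent
to $x\in J^\perp$ exactly when $q(y)$ is.
\item If $I$ meets some $D$, then $I\subset S_D$. Choose $j_0\in J\setminus J_D$, and
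let $r\colon S''\to S'$ equal $q$ on $S_D$ and $j_0$ elsewhere. Then $r$ takes
adjacent elements to adjacent or equal ones, so (A2) applies to $r(I)$ and $r(Y)$.
The resulting element is not $j_0$, which has no neighbour in $D$. So it comes from
an element of $Y\cap S_D$ adjacent to all of $I$.
\end{itemize}

\emph{The induction hypothesis applies to $S''$.} The set $J$ is isolated in $S''$.
An isolated set $J_1$ of $S'$ is disjoint from $J$. If one of its elements is
adjacent to $j\in J$, then all of them commute with $j$. So $J_1$ lies in $J^\perp$
or in a single $D$, and it remains isolated in $S''$. Now let $I$ be a bad set of
$S''$ with $|I|\geq|J|$. It lies neither in $J$ nor in any $\widetilde J_D$, so it
lies in $J^\perp$ or meets some $D$. It is therefore determined by $q(I)$, which is
a bad set of $S'$ of the same size, different from $J$.

\emph{Regluing.} Let $\phi''$ be a lift for $(S'',pq)$. The assignments
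$j\mapsto\phi''(j)$ and $j\mapsto\phi''(\tilde\jmath)$ define two lifts of the finite
group $W'_{J_D}$, both commuting with $\phi''(J^\perp)$. By
Lemma~\ref{lem:split}(3), some $u_D\in1+\mathfrak n$ commuting with
$\phi''(J^\perp)$ conjugates the second to the first. Define $\phi=\phi''$ on
$J\cup J^\perp$ and $\phi=\Ad(u_D)\phi''$ on $D$. Then $\phi q=\Ad(u_D)\phi''$ on all
of $S_D$. Every adjacent pair of $S'$ lies in the image of a piece, so $\phi$
respects the relations of $W'$.
\end{proof}

\section{An obstruction to formality}\label{sec:obstruction}

\subsection{Winding numbers}
Let $\mathbb R^S$ be the geometric representation of $W$, with simple roots $e_s$
and form $\langle e_s,e_t\rangle=-\cos(\pi/m_{st})$. We use its standard properties
\cite[Chapters 1, 5 and 6]{Humphreys}.

Fix $s,t\in S$ with $3\leq m_{st}<\infty$, and put $P=\langle s,t\rangle$ and
$\rho=st$. Write $w\in W$ as $\pi(w)\bar w$, where $\pi(w)\in P$ and $\bar w$ is
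shortest in $Pw$. Consider an edge $(w,wp)$, $p\in S$, of the Cayley graph of $W$,
with reflection $r=wpw\inv$. By Deodhar's lemma, $\pi$ contracts this edge if
$r\notin P$. Otherwise $\pi$ maps it to an edge with the same reflection in the
Cayley graph of $P$. The latter graph is a polygon, which we orient as
$1,s,st,\dots$. Every loop $\gamma$ in the Cayley graph of $W$ thus has a
\emph{winding number} $\deg\gamma$.

For adjacent $p,q$, let $\gamma(w;p,q)$ be the loop $w,wp,wpq,\dots$ of length
$2m_{pq}$. These \emph{relation loops} span the first homology of the Cayley graph.

\begin{lemma}\label{lem:winding}
Let $\gamma=\gamma(w;p,q)$. If $\rho\notin w\langle p,q\rangle w\inv$, then
$\deg\gamma=0$. Otherwise $w\langle p,q\rangle w\inv=P$, $\deg\gamma=\pm1$, and
$wpqw\inv=\rho^{\deg\gamma}$.
\end{lemma}

\begin{proof}
A loop of nonzero winding number has edges with reflections $s$ and $t$. This gives
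the first claim. In the second case, the image of $\rho-1$ equals both
$\mathbb Re_s+\mathbb Re_t$ and $w(\mathbb Re_p+\mathbb Re_q)$. The two dihedral
groups are generated by the reflections in the roots of this plane, so they
coincide. Then $\pi$ maps $\gamma$ isomorphically and $P$-equivariantly onto the
polygon of $P$. Left multiplication by $wpqw\inv$ advances $\gamma$ by two steps, as
$\rho$ does for the polygon of $P$.
\end{proof}

\begin{definition}
The pair $(s,t)$ is \emph{encircled} if for every finite set $X\subset W$ there is a
loop of nonzero winding number all of whose vertices $w$ satisfy
$w\inv\rho w\notin X$.
\end{definition}

\begin{example}
In type $\widetilde A_2$ the Cayley graph is the hexagonal lattice, and $\rho$ is a
rotation about the centre of a hexagon. Large loops around this hexagon show that
$(s,t)$ is encircled.
\end{example}

\begin{proposition}\label{prop:obstruction}
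If some pair is encircled, then $A$ is not formal.
\end{proposition}

In the rest of this section we assume that $A$ is formal and show that no pair is
encircled.

\subsection{The defect of the dihedral relations}
By Lemma~\ref{lem:weights} there is an equivalence $A\simeq H$ of bigraded dg
algebras which is the identity on homology. Since $F$ is cofibrant, the composite
$F\to\Omega\to A\simeq H$ is represented by a dg algebra map $f\colon F\to H$. It
need not be the standard map, but it agrees with it in weight one. So its twisting
cochain is
\[
\tau=\tau_1+\tau_2+\cdots,\qquad\tau_n\in\KK^1_n,\qquad\tau^2=0.
\]
As $\KK$ vanishes in negative degrees, \eqref{eq:E} identifies $E(A)$ with the
centralizer of $\tau$ in $\KK^0\rtimes\widehat W$.

Put $U_n=1+\KK^0_{\geq n}$. Then $G$ is a subgroup of $U_1\rtimes W$, where $W$ is
embedded by $w\mapsto w\hat w$. For a reflection $r\in W$ put
\[
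\omega_r:=\pm\theta_{\alpha_r}\xi_{\alpha_r^\vee}\,r\in\KK^0_1,
\]
with the sign of Lemma~\ref{lem:leading}. The tensor $\alpha_r\otimes\alpha_r^\vee$
is the operator $1-r$, so $w\cdot\omega_r=\omega_{wrw\inv}$. Since
$r(\alpha_{r'})-\alpha_{r'}$ is a multiple of $\alpha_r$, we have
\begin{equation}\label{eq:omega}
\omega_r\omega_{r'}=
\theta_{\alpha_r}\xi_{\alpha_r^\vee}\theta_{\alpha_{r'}}\xi_{\alpha_{r'}^\vee}\,rr'
=\omega_{r'}\omega_{r'rr'}.
\end{equation}
For adjacent $s,t$ this gives $\omega_s\omega_t\neq0$. Indeed, if the two roots or
the two coroots were proportional, then $st$ would be unipotent of finite order on
$V$, contradicting faithfulness.

For $p\in S$, the element $\nu_p$ comes from $E(F)$, and $f$ is standard in weight
one. So Lemma~\ref{lem:leading} gives its leading term in $\KK^0\hat p$. Thus
$T_p^2=1+\nu_pT_p\equiv1+\omega_p$ modulo arity $\geq2$. Define elements of $E(A)$
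by
\[
L_p:=\log T_p^2,\qquad\sigma_p:=e^{-L_p/2}T_p.
\]
Then $L_p$ has leading term $\omega_p$, and $\sigma_p^2=1$.

\begin{lemma}\label{lem:defect}
Let $p,q$ be adjacent, $m=m_{pq}$, and $r_j=(pq)^{j-1}p$. Then
\[
(\sigma_p\sigma_q)^m\equiv1+\kappa_{p,q}\pmod{U_3},\qquad
\kappa_{p,q}:=-\frac14\sum_{1\leq i<j\leq m}[\omega_{r_i},\omega_{r_j}].
\]
\end{lemma}

\begin{proof}
For a word $z$, let $T_z$ and $\sigma_z$ be the corresponding products. Let $x_j$
and $y_j$ be the alternating words of length $j$ starting with $p$ and $q$
respectively. Moving exponentials to the left gives
\[
T_{x_m}=e^{M_1/2}\cdots e^{M_m/2}\sigma_{x_m},\qquad
T_{y_m}=e^{M'_m/2}\cdots e^{M'_1/2}\sigma_{y_m}.
\]
Here $M_j=\Ad(\sigma_{x_{j-1}})L_a$ and $M'_j=\Ad(\sigma_{y_{m-j}})L_b$, where $a$
and $b$ are the last letters of $x_j$ and $y_{m-j+1}$. Both have leading term
$\omega_{r_j}$.

We claim that $M_j\equiv M'_j$ modulo arity $\geq3$. Let $z$ be the reverse of
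$y_{m-j}$ followed by $x_{j-1}$. Then $za$ and $bz$ are the two sides of the braid
relation, so $\Ad(T_z)L_a=L_b$. Moreover
$T_z\equiv(1+\frac12\sum_{r\neq b}\omega_r)\sigma_z$ modulo $U_2$, where $r$ runs over
the reflections in $\langle p,q\rangle$. By \eqref{eq:omega} this sum commutes with
$\omega_b$. Hence $\Ad(\sigma_z)L_a\equiv L_b$ modulo arity $\geq3$, which is the
claim.

The equality $T_{x_m}=T_{y_m}$ now gives
\[
(\sigma_p\sigma_q)^m=\sigma_{x_m}\sigma_{y_m}\inv\equiv
\big(e^{M_1/2}\cdots e^{M_m/2}\big)\inv e^{M_m/2}\cdots e^{M_1/2}
\equiv1+\kappa_{p,q}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:component}
The $\rho$-component of $w\cdot\kappa_{p,q}$ is
$\deg\gamma(w;p,q)\cdot\frac{m_{st}-2}{4}\,\omega_s\omega_t$.
\end{lemma}

\begin{proof}
If $\rho\notin w\langle p,q\rangle w\inv$, both sides vanish. Otherwise
$m:=m_{pq}=m_{st}\geq3$. By \eqref{eq:omega}, the product $\omega_r\omega_{r'}$ is
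unchanged by the move $(r,r')\mapsto(r',r'rr')$. This move permutes transitively the
$m$ factorizations of $\rho$ into two reflections of $P$. So each of them gives
$\omega_s\omega_t$.

We have $r_ir_j=(pq)^{i-j}$. Of the $m$ factorizations $r_ir_j$ of $pq$, exactly one
has $i<j$. For $(pq)\inv$, exactly one has $i>j$. Hence the $\rho$-component is
$\pm\frac{m-2}4\omega_s\omega_t$ when $wpqw\inv=\rho^{\pm1}$. Now apply
Lemma~\ref{lem:winding}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:obstruction}}
By Lemma~\ref{lem:defect}, the $\sigma_p$ define a homomorphism
$W\to(U_1/U_2)\rtimes W$. Write it as $w\mapsto(1+u(w))w\hat w$, where
$u\colon W\to\KK^0_1$ is a $1$-cocycle. Products of the $\sigma_p$ commute with
$\tau$. In arity two this says that $w\cdot\tau_2-\tau_2=[\tau_1,u(w)]$. Also
$[\tau_1,\tau_2]=0$, because $\tau^2=0$. By Lemma~\ref{lem:square}, $u\cup u$ is the
coboundary of some $e\colon W\to\KK^0_2$. Therefore
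\[
w\longmapsto(1+u(w)-e(w))\,w\hat w
\]
is a homomorphism to $(U_1/U_3)\rtimes W$. Its value on $p\in S$ has the form
$(1+b_p)\sigma_p$ with $b_p\in\KK^0_2$.

Assign $\beta(w,wp):=w\cdot b_p$ to each oriented edge of the Cayley graph. The
Coxeter relations for the elements $(1+b_p)\sigma_p$ say that $\beta$ changes sign
with the orientation, and that its sum along $\gamma(w;p,q)$ is
$-w\cdot\kappa_{p,q}$. Let $\beta_\rho$ be the $\rho$-component of $\beta$. By
Lemma~\ref{lem:component},
\begin{equation}\label{eq:stokes}
\sum_{\text{edges of }\gamma}\beta_\rho=
-\deg\gamma\cdot\frac{m_{st}-2}{4}\,\omega_s\omega_t
\end{equation}
for all relation loops $\gamma$, and hence for all loops.

Let $X$ be the finite set of $v\in W$ such that some $b_p$ has a nonzero
$v$-component. Then $\beta_\rho(w,wp)=0$ unless $w\inv\rho w\in X$. If $(s,t)$ were
encircled, there would be a loop for which the left side of \eqref{eq:stokes}
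vanishes and the right side does not.\qed

\section{Loops in the Cayley graph}\label{sec:loops}

It remains to find an encircled pair in every system which is not admissible. Note
that a pair which is encircled in a standard parabolic subgroup is encircled in $W$.

\subsection{Cocompact reflection groups}

\begin{lemma}\label{lem:cocompact}
Let $W$ be the reflection group of a compact Coxeter polytope $\Sigma$ in Euclidean
or hyperbolic space. Then every pair with $3\leq m_{st}<\infty$ is encircled.
\end{lemma}

\begin{proof}
The fixed set of $P$ is totally geodesic of codimension two. Take a circle of large
radius about it in an orthogonal plane. Perturb the circle so that it misses the
codimension two faces of the tiling and is transverse to the walls. The tiles
$w\Sigma$ which it traverses form a loop in the Cayley graph. Since $\pi(w)$ records
the chamber of $P$ containing $w\Sigma$, the winding number is $\pm1$. For each
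vertex $w$, the element $w\inv\rho w$ moves some point of $\Sigma$ by a distance
which tends to infinity with the radius. The elements of a finite set $X$ move the
points of $\Sigma$ by a bounded distance.
\end{proof}

\subsection{Pushing paths to infinity}
The next lemma covers systems such as the one in Example~\ref{ex:pyramid}. Step~2 of
its proof adapts the fan argument of Mihalik \cite{Mihalik}.

\begin{lemma}\label{lem:push}
Let $S=J\sqcup D$, and assume the following.
\begin{enumerate}
\item $J$ is spherical, and its Coxeter diagram is a path $a,b_1,\dots,b_k,c$ with
$k\geq1$.
\item $Q=D\cup\{a,c\}$ is an induced cycle $a,x,\dots,y,c$ in $\Gamma$, of length at
least four, with all labels $2$.
\item Both $x$ and $y$ are adjacent to every $b_i$.
\end{enumerate}
Then some pair in $J$ is encircled.
\end{lemma}

\begin{proof}
For any clique $Z$, the set $S\setminus Z$ is nonempty and connected. Indeed,
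$Q\setminus Z$ is a nonempty path, and each $b_i$ is adjacent to the four vertices
$a,c,x,y$, of which at most two lie in $Z$. Applying this to $Z\setminus\{p\}$ shows
that each $p\in Z$ has a neighbour outside $Z$.

Let $v_0=b_1\cdots b_k$. The root $v_0e_c$ has support $J\setminus\{a\}$, so
$\langle e_a,v_0e_c\rangle<0$. Every positive root in the plane spanned by $e_a$ and
$v_0e_c$ is a nonnegative combination of them, as one sees from the coefficients of
$e_a$ and $e_c$. So they are the simple roots of a rank two parabolic subsystem for
$W_J$. Hence there are $w_0\in W_J$ and $s,t\in J$ with $m_{st}\geq3$ such that
$w_0\inv e_s=e_a$ and $w_0\inv e_t=v_0e_c$. We show that $(s,t)$ is encircled.

Put $\lambda_w=w\inv(e_s+e_t)$. Let $\GG$ be the induced subgraph of the Cayley graph
on those $w$ for which $w\inv e_s$ and $w\inv e_t$ are positive and the support of
$\lambda_w$ contains $J$. On $\GG$ we have $\pi=1$. The \emph{height} of $w\in\GG$ is
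the sum of the coefficients of $\lambda_w$. Only finitely many heights lie below a
given bound, because $W$ is discrete in $\mathrm{GL}(\mathbb R^S)$ and so a bounded
set contains finitely many roots. We write $\GG_{>h}$ and $\GG_{\geq h}$ for the
subgraphs defined by height.

If $w\in\GG$ and $\langle\lambda_w,e_p\rangle\leq0$, then $wp\in\GG$. Indeed, $e_p$
is neither $w\inv e_s$ nor $w\inv e_t$, since these pair positively with $\lambda_w$.
Moreover $\lambda_{wp}=\lambda_w-2\langle\lambda_w,e_p\rangle e_p$, so no coefficient
decreases. The height increases strictly if and only if $p$ lies outside
\[
Z(w):=\{p\in S:\langle\lambda_w,e_p\rangle\geq0\}.
\]

\emph{Step 1: $Z(w)$ is a clique for all $w\in\GG$.} Suppose $m_{pq}=\infty$. Then
$\langle e_p+e_q,e_j\rangle\leq0$ for all $j\in S$. The inequality is strict for some
$j\in J$. To see this, assume $p\in D$, as we may. If $q\notin J$, take $j\in\{a,c\}$
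not adjacent to $p$. If $q\in J$, take $j\in J$ with $m_{qj}\geq3$. Hence
$\langle\lambda_w,e_p+e_q\rangle<0$, and $p,q$ are not both in $Z(w)$.

\emph{Step 2: vertices of $\GG_{>N}$ which are connected in $\GG$ are connected in
$\GG_{>N}$.} It suffices to show that $\pi_0(\GG_{>h})\to\pi_0(\GG_{\geq h})$ is
injective for each height $h$. Let $w$ have height $h$. Let $p,q$ be adjacent, with
$\langle\lambda_w,e_p\rangle\leq0$ and $\langle\lambda_w,e_q\rangle<0$. If
$v\in\langle p,q\rangle$, $r\in\{p,q\}$ and $vr>v$, then $ve_r$ is a positive root of
$\langle p,q\rangle$. So
\[
\langle\lambda_{wv},e_r\rangle=\langle\lambda_w,ve_r\rangle\leq0,
\]
with strict inequality unless $ve_r=e_p$. It follows that the polygon
$w\langle p,q\rangle$ lies in $\GG$, and that all its vertices other than $w$ and
possibly $wp$ have height $>h$.

The neighbours of $w$ in $\GG_{>h}$ are the $wq$ with $q\notin Z(w)$. By Step~1, the
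set $S\setminus Z(w)$ is nonempty and connected. The polygons just described then
show that these neighbours lie in a single component $c(w)$ of $\GG_{>h}$. If
$wp\in\GG$ also has height $h$, then $\langle\lambda_w,e_p\rangle=0$. Choose
$q\notin Z(w)$ adjacent to $p$. The polygon $w\langle p,q\rangle$ shows that
$c(w)=c(wp)$. So the map sending a vertex of $\GG_{>h}$ to its component extends to a
locally constant function on $\GG_{\geq h}$, as required.

\emph{Step 3: a path between the two walls.} Let $v\in\langle b_1,\dots,b_k\rangle$.
The roots $v\inv e_a$ and $v\inv v_0e_c$ have coefficient $1$ at $a$ and at $c$
respectively, so they are positive. They are not orthogonal, so the union of their
supports is connected in the Coxeter diagram and hence equals $J$. Thus
$w_0v\in\GG$. In particular $w_0$ is connected in $\GG$ to $w_1:=w_0v_0$, which
satisfies $w_1\inv e_t=e_c$.

The generators $x$ and $c$ commute with $a$ and are not adjacent. By Step~1,
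multiplication by one of them increases the height, at any vertex of $\GG$. Starting
from $w_0$ we can therefore reach, for any $N$, a vertex $w\in\GG_{>N}$ with
$w\inv e_s=e_a$. Starting from $w_1$ and using $y$ and $a$, we likewise reach
$w'\in\GG_{>N}$ with $(w')\inv e_t=e_c$. By Step~2 there is a path from $w$ to $w'$
in $\GG_{>N}$.

\emph{Step 4: the loop.} Since $sw=wa$ and $tw'=w'c$, the $P$-translates of this path
join up to a loop of winding number $\pm1$. For a vertex $gv$ of the loop, with
$g\in P$ and $v\in\GG_{>N}$, we have $(gv)\inv\rho\,gv=v\inv\rho^{\pm1}v$. This
element determines the plane $v\inv(\mathbb Re_s+\mathbb Re_t)$, which contains
finitely many roots, and so it bounds the height of $v$. For large $N$ it therefore
lies outside any given finite set.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
If $(W,S)$ is admissible, apply Proposition~\ref{prop:lift} to the identity map and
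then use Lemma~\ref{lem:split}(1). Otherwise, by Proposition~\ref{prop:obstruction},
it suffices to find an encircled pair.

Suppose (A1) fails, and let $J$ be a minimal non-spherical clique. It is irreducible
with $|J|\geq3$, so it contains a pair with $3\leq m_{st}<\infty$. An infinite Coxeter
group whose proper standard parabolic subgroups are all finite is the reflection group
of a compact Euclidean or hyperbolic simplex \cite[Theorem 6.9.1]{Davis}. So
Lemma~\ref{lem:cocompact} applies to $W_J$.

Suppose (A2) fails, and choose a counterexample $(J,D)$ with $|J|+|D|$ minimal. The
Coxeter diagram of $J$ is a tree with at least two vertices. Let $a,c$ be distinct
leaves. By minimality there are $x\in D$ adjacent to all of $J\setminus\{c\}$ and
$y\in D$ adjacent to all of $J\setminus\{a\}$. Then $x$ is not adjacent to $c$ and $y$
is not adjacent to $a$, so $x\neq y$.

A shortest path from $x$ to $y$ in $D$ still gives a counterexample, so it is all of
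$D$. If some $z\in D\setminus\{y\}$ were adjacent to $c$, the subpath from $x$ to $z$
would give a smaller counterexample. So $y$ is the only neighbour of $c$ in $D$, and
likewise $x$ is the only neighbour of $a$ in $D$. The path from $a$ to $c$ in the
Coxeter diagram of $J$ now violates (A2) together with $D$, so it is all of $J$.

Thus $Q=D\cup\{a,c\}$ is an induced cycle of length at least four. If one of its
labels exceeds $2$, then $W_Q$ is the reflection group of a compact hyperbolic polygon
\cite[Section 6.5]{Davis}, and Lemma~\ref{lem:cocompact} applies. Otherwise
$m_{ac}=2$, so $|J|\geq3$, and Lemma~\ref{lem:push} applies to $J\cup D$.\qed

\end{document}
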